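\documentclass[a4paper,10pt]{article}
\usepackage[a4paper,total={426pt,674pt}]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}
\DeclareMathOperator{\dive}{div}

\title{Stable shapes for the clamped plate are balls\\ in dimension at least five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Rayleigh Conjecture, now settled in every dimension, identifies the ball as the global minimiser of the principal eigenvalue of the clamped plate at fixed volume. It leaves open whether other local minimisers exist. We show that they do not when $d\geq5$: an open set of finite measure whose eigenvalue cannot be lowered at first or second order by a smooth deformation is a ball, up to a set of zero capacity. Nothing is assumed on the regularity, boundedness or topology of the set, on the multiplicity of the eigenvalue, or on the sign or mean value of the eigenfunction. The proof adds up the second variations along $d$ vector fields tangent to concentric spheres. We also show that the second order condition cannot be dropped. In every dimension $d\geq3$ there is a connected critical shape, with simple principal eigenvalue, which is not a ball.
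\end{abstract}

\section{Introduction}

Rayleigh claimed in 1877 that the circular plate has the lowest principal frequency among clamped plates of given area. For an open set $\Omega\subseteq\R^d$ with $0<|\Omega|<\infty$, the square of this frequency is the least eigenvalue of the problem $\Delta^2u=\Gamma u$, $u\in H_0^2(\Omega)$, namely
\begin{equation}\label{eq:var}
\Gamma(\Omega)=\min_{\substack{v\in H_0^2(\Omega)\\ v\neq0}}\frac{E(v)}{M(v)},\qquad E(v):=\int_{\R^d}(\Delta v)^2,\quad M(v):=\int_{\R^d}v^2.
\end{equation}
Functions of $H_0^2(\Omega)$ are always extended by zero. Minimising $\Gamma$ at fixed volume amounts to minimising the scale-invariant functional
$$
G(\Omega):=|\Omega|^{4/d}\,\Gamma(\Omega),
$$
and the Rayleigh Conjecture asserts that $G(\Omega)\geq G(B)$ for any ball $B$. We say that $\Omega$ is a ball \emph{up to a set of zero capacity} if there is a ball $B\supseteq\Omega$ with $H_0^2(\Omega)=H_0^2(B)$.

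The main difficulty is that the first eigenfunction may change sign. Szeg\H{o} \cite{szego} proved the inequality when it does not. Building on Talenti's work \cite{talenti}, Nadirashvili \cite{nadirashvili} settled the case $d=2$, and Ashbaugh and Benguria \cite{AB} the cases $d=2,3$. The other dimensions were obtained very recently, for all open sets of finite measure: $d=4,5$ by Suragan \cite{suragan} and by Dai, Sun and Zhang \cite{DSZ45}, and $d\geq6$ by Dai, Sun and Zhang \cite{DSZ6}. These proofs compare $\Omega$ directly with the ball. They identify the global minimisers of $G$, but do not exclude local ones.

Another line of work asks what the optimality conditions say about the shape. Mohr \cite{mohr} used the conditions of first and second order to show that a regular planar optimal shape is a disk. In any dimension, Leylekian \cite{leylekian} showed that a $C^4$ optimal shape has a simple first eigenvalue, and that its $L^2$-normalised eigenfunction satisfies
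\begin{equation}\label{eq:alpha}
|\Delta u|=\alpha:=\sqrt{\frac{4\Gamma(\Omega)}{d|\Omega|}}\qquad\text{on }\partial\Omega.
\end{equation}
If moreover $\partial\Omega$ is connected, his main theorem states that $|\int_\Omega u|\geq|\int_Bu_B|$, with equality only if $\Omega$ is a ball. Here $u_B$ is the normalised first eigenfunction of a ball $B$ of the same volume. He also concludes that $\Omega$ is a ball when $\partial_n\Delta u$ is constant on $\partial\Omega$, or under a hypothesis on the critical values of $u$ \cite{leylekian2}. For the overdetermined problem (\ref{eq:alpha}) itself, Dalmasso \cite{dalmasso} obtained the same conclusion when $u$ has one sign; see the discussion in \cite{buoso}. Each of these higher-dimensional results needs a regular boundary and an extra condition on $u$.

The purpose of this paper is to remove both requirements, and to replace optimality by its infinitesimal version. Given $V\in C_c^\infty(\R^d,\R^d)$, we denote its flow by $\Phi_t$ and set $\Omega_t:=\Phi_t(\Omega)$.

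\begin{definition}
An open set $\Omega$ with $0<|\Omega|<\infty$ is \emph{critical} if $G(\Omega_t)=G(\Omega)+o(t)$ for every $V\in C_c^\infty(\R^d,\R^d)$. It is \emph{stable} if, for every such $V$,
\begin{equation}\label{eq:S}\tag{S}
\limsup_{t\to0^+}\frac{G(\Omega_t)-G(\Omega)}{t^2}\geq0.
\end{equation}
\end{definition}

Optimal shapes and local minimisers are stable (see section \ref{sec:consequences}). So is any critical shape with nonnegative second shape derivative. Our main result is the following.

\begin{theorem}\label{thm:stable}
Let $d\geq5$ and let $\Omega\subseteq\R^d$ be an open set with $0<|\Omega|<\infty$. If $\Omega$ is stable, then $\Omega$ is a ball, up to a set of zero capacity.
\end{theorem}

\begin{remarque}
The converse follows from the Rayleigh inequality \cite{suragan,DSZ45,DSZ6}, so the stable shapes are completely classified for $d\geq5$. That inequality is not used in the proof of Theorem \ref{thm:stable}.
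\end{remarque}

The proof rests on what we call the angular averaging principle. We deform $\Omega$ along $d$ vector fields which act conformally on each sphere about a suitable point. Summed over these fields, the second variations of the volume and of $M$ vanish, while that of $E$ is negative unless the eigenfunction is radial. The idea of summing second variations over the conformal fields of a sphere goes back to Lawson and Simons \cite{LS} and Xin \cite{xin}, and the choice of the centre is in the spirit of Hersch \cite{hersch}. Classifications of stable shapes are known for the perimeter \cite{BdC} and for the Dirichlet Laplacian on spheres \cite{spheres}. See also \cite{AT} for symmetry of solutions with low Morse index.

One would like to replace ``stable'' by ``critical'' in Theorem \ref{thm:stable}. Our second result shows that this is impossible, even for connected sets with simple eigenvalue.

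\begin{theorem}\label{thm:critical}
Let $d\geq3$. There is a connected open set $\Omega\subseteq\R^d$, obtained by removing finitely many $(d-2)$-dimensional spheres from a ball $B$, such that $\Omega$ is critical, $\Gamma(\Omega)$ is simple, and $\Gamma(\Omega)>\Gamma(B)$.
\end{theorem}

We leave two questions open. Our argument does not classify stable shapes in dimensions $d\leq4$. Nor do we know whether a critical shape other than a ball can be connected and have a smooth boundary.

Section \ref{sec:averaging} establishes the angular averaging principle, and section \ref{sec:derivatives} collects the shape derivatives we need. In section \ref{sec:symmetry} we show that the first eigenfunctions of a stable shape are radial. Theorem \ref{thm:stable} and Theorem \ref{thm:critical} are proved in section \ref{sec:proofs}, and section \ref{sec:consequences} gives two consequences of Theorem \ref{thm:stable}.

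\section{Angular averaging principle}\label{sec:averaging}

Throughout, $d\geq3$. We write $x=e^s\theta$ with $s\in\R$ and $\theta\in\Sph$. The gradient and the Laplacian on $\Sph$ are denoted by $\nabla_\theta$ and $\Delta_\theta$, and $\nabla_\theta v$ is viewed as a vector of $\R^d$. Set
$$
L:=|x|^2\Delta=\partial_s^2+(d-2)\partial_s+\Delta_\theta,\qquad
\langle f,g\rangle:=\int_{\R^d}\frac{f\cdot g}{|x|^4}\,dx=\int_\R\int_{\Sph}f\cdot g\;e^{(d-4)s}\,d\theta\,ds.
$$
With $\|\cdot\|$ the associated norm, $E(v)=\|Lv\|^2$. The functions $\nabla_\theta v$, $\partial_s\nabla_\theta v$, $\Delta_\theta v$ and $Lv$ are bounded pointwise by a constant times $|x||\nabla v|+|x|^2|D^2v|$. By Hardy's inequality, their norms are therefore controlled by $\|v\|_{H^2(\R^d)}$.

\begin{lemma}\label{lem:cross}
For all $v\in H^2(\R^d)$,
$$
\langle Lv,\Delta_\theta v\rangle=\|\Delta_\theta v\|^2+\|\partial_s\nabla_\theta v\|^2+(d-4)\|\nabla_\theta v\|^2.
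$$
\end{lemma}

\begin{proof}
By density we may take $v\in C_c^\infty(\R^d)$. Then $\omega:=\nabla_\theta v$ and $\partial_s\omega$ are $O(e^s)$ as $s\to-\infty$, so integrations by parts in $s$ produce no boundary term. Integrating by parts in $\theta$ and then in $s$,
$$
\langle Lv,\Delta_\theta v\rangle-\|\Delta_\theta v\|^2=-\langle\partial_s^2\omega+(d-2)\partial_s\omega,\omega\rangle=\|\partial_s\omega\|^2-2\langle\partial_s\omega,\omega\rangle.
$$
One more integration gives $-2\langle\partial_s\omega,\omega\rangle=(d-4)\|\omega\|^2$.
\end{proof}

Let $V\in C_c^\infty(\R^d,\R^d)$ and $J_t:=\det D\Phi_t$. For $f\in L^1(\R^d)$ and $v\in H^2(\R^d)$, a change of variables gives
\begin{equation}\label{eq:pullback}
\int f\circ\Phi_{-t}=\int fJ_t,\qquad E(v\circ\Phi_{-t})=\int(A_t:D^2v+b_t\cdot\nabla v)^2J_t.
\end{equation}
The coefficients $A_t,b_t,J_t$ are smooth in $(t,x)$, and equal $\mathrm{Id},0,1$ outside the support of $V$. Both integrals are thus smooth in $t$. Their derivatives at $t=0$ depend continuously on $f\in L^1$ and on $v\in H^2$ respectively.

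Now fix $\chi\in C_c^\infty(\R)$ with $0\leq\chi\leq1$ and $\chi=1$ near $0$, and let $\chi_n(s):=\chi(s/n)$. For $1\leq i\leq d$, consider the field
\begin{equation}\label{eq:fields}
V^{i,n}(x):=\chi_n(\log|x|)\left(|x|e_i-\frac{x_i\,x}{|x|}\right).
\end{equation}
It is smooth, compactly supported and tangent to the spheres centred at $0$. Its flow is denoted by $\Phi^{i,n}_t$.

\begin{proposition}\label{prop:averaging}
Let $f\in L^1(\R^d)$ and $v\in H^2(\R^d)$. All derivatives being taken at $t=0$, we have
\begin{equation}\label{eq:mass}
\frac{d}{dt}\int f\circ\Phi^{i,n}_{-t}=-(d-1)\int f\chi_n\theta_i,\qquad\sum_{i=1}^d\frac{d^2}{dt^2}\int f\circ\Phi^{i,n}_{-t}=0,
\end{equation}
and
\begin{equation}\label{eq:energy}
\lim_{n\to\infty}\frac12\sum_{i=1}^d\frac{d^2}{dt^2}E(v\circ\Phi^{i,n}_{-t})=-\mathcal N(v),
\end{equation}
where
$$
\mathcal N(v):=2(d-3)\|\partial_s\nabla_\theta v\|^2+2(d-5)\|\Delta_\theta v\|^2+(d-3)(d-5)\|\nabla_\theta v\|^2.
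$$
In particular, if $d\geq5$, then $\mathcal N(v)>0$ unless $v$ is radial.
\end{proposition}

\begin{proof}
Let $X_i:=e_i\cdot\nabla_\theta=\nabla_\theta\theta_i\cdot\nabla_\theta$, so that $V^{i,n}\cdot\nabla=\chi_nX_i$. The Hessian of $\theta_i$ on $\Sph$ is $-\theta_i$ times the metric, and the Ricci tensor is $d-2$ times the metric. Hence
\begin{equation}\label{eq:algebra}
\sum_i\theta_iX_i=0,\qquad\sum_i(X_ig)^2=|\nabla_\theta g|^2,\qquad\sum_iX_i^2=\Delta_\theta,
\end{equation}
and Bochner's formula gives
\begin{equation}\label{eq:commutator}
\Delta_\theta X_ig=X_i\Delta_\theta g+(d-3)X_ig-2\theta_i\Delta_\theta g.
\end{equation}
The first formula in (\ref{eq:mass}) follows from $\dive V^{i,n}=-(d-1)\chi_n\theta_i$. For $f\in C_c^\infty(\R^d)$, the sum in (\ref{eq:mass}) equals $\int\chi_n^2\Delta_\theta f=0$, and the general case follows by density.

We turn to (\ref{eq:energy}). Let $S_n(v)$ be the expression under the limit, and assume first that $v\in C_c^\infty(\R^d)$. By (\ref{eq:algebra}),
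\begin{equation}\label{eq:Sn}
S_n(v)=\sum_i\|L(\chi_nX_iv)\|^2+\langle Lv,L(\chi_n^2\Delta_\theta v)\rangle.
\end{equation}
Set $C:=2\chi_n'\partial_s+\chi_n''+(d-2)\chi_n'$ and $K:=C+(d-3)\chi_n$. These operators commute with angular derivatives, and
$$
L(\chi_ng)=\chi_nLg+Cg,\qquad L(\chi_n^2g)=\chi_n^2Lg+2\chi_nCg+2(\chi_n')^2g.
$$
By (\ref{eq:commutator}), $L(\chi_nX_iv)=X_i(\chi_nLv+Kv)-2\chi_n\theta_i\Delta_\theta v$. Using (\ref{eq:algebra}) and integrating by parts on $\Sph$, the two terms of (\ref{eq:Sn}) become
\begin{align*}
\sum_i\|L(\chi_nX_iv)\|^2&=\|\nabla_\theta(\chi_nLv+Kv)\|^2+4\|\chi_n\Delta_\theta v\|^2,\\
\langle Lv,L(\chi_n^2\Delta_\theta v)\rangle&=-\big\langle\nabla_\theta Lv,\nabla_\theta\big(\chi_n^2Lv+2\chi_nCv+2(\chi_n')^2v\big)\big\rangle.
\end{align*}
In the sum, the terms $\|\chi_n\nabla_\theta Lv\|^2$ and $2\langle\chi_n\nabla_\theta Lv,\nabla_\theta Cv\rangle$ cancel. A last integration by parts on $\Sph$ leaves
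$$
S_n(v)=-2\big\langle Lv,\big((d-3)\chi_n^2-(\chi_n')^2\big)\Delta_\theta v\big\rangle+\|K\nabla_\theta v\|^2+4\|\chi_n\Delta_\theta v\|^2.
$$
Both sides are continuous on $H^2(\R^d)$, so this holds for every $v\in H^2(\R^d)$. By dominated convergence,
$$
S_n(v)\longrightarrow-2(d-3)\langle Lv,\Delta_\theta v\rangle+(d-3)^2\|\nabla_\theta v\|^2+4\|\Delta_\theta v\|^2,
$$
which is $-\mathcal N(v)$ by Lemma \ref{lem:cross}.

Finally, if $d\geq5$ and $\mathcal N(v)\leq0$, then $\nabla_\theta v$ does not depend on $s$. Its norm is finite while $\int_\R e^{(d-4)s}ds=\infty$, so it vanishes.
\end{proof}

\begin{remark}
For $d=3,4$ the coefficient of $\|\Delta_\theta v\|^2$ is negative, and $\mathcal N$ takes negative values on functions that oscillate rapidly in $\theta$. This is the origin of the restriction in Theorem \ref{thm:stable}.
\end{remark}

\section{Shape derivatives}\label{sec:derivatives}

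Since $\Gamma(\Omega)$ may be multiple and $\partial\Omega$ irregular, we differentiate the Rayleigh quotient of a transported eigenfunction. Given $u\in H_0^2(\Omega)\setminus\{0\}$ and $V\in C_c^\infty(\R^d,\R^d)$, put $u_t:=u\circ\Phi_{-t}\in H_0^2(\Omega_t)$ and
$$
e(t):=\frac{E(u_t)}{E(u)},\qquad m(t):=\frac{M(u_t)}{M(u)},\qquad w(t):=\frac{|\Omega_t|}{|\Omega|}.
$$
These functions are smooth by (\ref{eq:pullback}). We write $e',e''$, and so on, for their derivatives at $0$.

\begin{lemma}\label{lem:conditions}
If $\Omega$ is stable and $u$ is any first eigenfunction, then for every $V$,
\begin{align}
e'-m'+\tfrac4dw'&=0,\label{eq:first}\\
e''-m''+\tfrac4dw''&\geq\tfrac4dw'\left(\left(1+\tfrac4d\right)w'-2m'\right).\label{eq:second}
\end{align}
\end{lemma}

\begin{proof}
By (\ref{eq:var}), the smooth function $R:=w^{4/d}e/m$ satisfies $R(t)\geq G(\Omega_t)/G(\Omega)$ and $R(0)=1$. Condition (\ref{eq:S}), applied to $V$ and $-V$, gives $R'(0)=0$ and then $R''(0)\geq0$. The first relation is (\ref{eq:first}). The second reads
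$$
e''-m''+\tfrac4dw''\geq(e')^2-(m')^2+\tfrac4d(w')^2,
$$
and (\ref{eq:second}) follows by eliminating $e'$.
\end{proof}

We also need Hadamard's formula for an eigenfunction of arbitrary rank.

\begin{lemma}\label{lem:hadamard}
Let $A$ be a smooth bounded open set and let $u\in H_0^2(A)$ solve $\Delta^2u=\mu u$ in $A$, with $u\neq0$. Then
$$
E(u)\,(e'-m')=-\int_{\partial A}(\Delta u)^2\,V\cdot\vec n.
$$
\end{lemma}

\begin{proof}
By elliptic regularity \cite[Theorem 2.20]{GGS}, $u\in C^\infty(\overline A)$. Since $E(u)=\mu M(u)$, the left-hand side is the derivative at $0$ of $\int_{\Phi_t(A)}\big((\Delta u_t)^2-\mu u_t^2\big)$. With $\psi:=V\cdot\nabla u$, this derivative equals
$$
\int_{\partial A}(\Delta u)^2V\cdot\vec n-2\int_A(\Delta u\,\Delta\psi-\mu u\psi).
$$
On $\partial A$ we have $\psi=0$ and $\partial_n\psi=\Delta u\,V\cdot\vec n$. By Green's formula, the last integral is $\int_{\partial A}(\Delta u)^2V\cdot\vec n$.
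\end{proof}

\section{Symmetry of the eigenfunction}\label{sec:symmetry}

\begin{proposition}\label{prop:radial}
Let $d\geq5$ and let $\Omega$ be stable. After a translation, every first eigenfunction of $\Omega$ is radial.
\end{proposition}

\begin{proof}
Consider $F(a):=\int_\Omega(|x-a|-|x|)\,dx$. By dominated convergence, $F$ is $C^1$ and $F(a)/|a|\to|\Omega|$ as $|a|\to\infty$. Thus $F$ has a minimum point, which we take as the origin. The condition $\nabla F(0)=0$ reads
\begin{equation}\label{eq:centre}
\int_\Omega\theta_i\,dx=0,\qquad1\leq i\leq d.
\end{equation}
Let $u$ be a first eigenfunction. We apply (\ref{eq:second}) to the fields $V^{i,n}$ and sum over $i$. By (\ref{eq:mass}) with $f=u^2$ and $f=\mathbf 1_\Omega$, the sums of the $m''$ and of the $w''$ vanish. Moreover $|m'|\leq d-1$, and $w'\to0$ as $n\to\infty$ thanks to (\ref{eq:centre}). Passing to the limit with (\ref{eq:energy}), we obtain $\mathcal N(u)\leq0$. Hence $u$ is radial.
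\end{proof}

The next lemma will rule out spherical shells. Radial functions are identified with their profiles, and primes now denote derivatives in $r=|x|$.

\begin{lemma}\label{lem:shell}
Let $0<a<b<\infty$, and let $u\neq0$ be a radial solution of $\Delta^2u=\mu u$ on $[a,b]$ with $u=u'=0$ at $a$ and at $b$. Then $u''(a)^2>u''(b)^2$.
\end{lemma}

\begin{proof}
Let $h:=\Delta u$ and $y:=u'/r$, so that $h=ry'+dy$. The function $P:=h^2-2u'h'+\mu u^2$ equals $(u'')^2$ at both ends. Using $h-u''=(d-1)y$ and $\mu u-h''=(d-1)h'/r$, we find $P'=4(d-1)yh'$. As $y$ vanishes at both ends but not identically,
$$
P(b)-P(a)=-4(d-1)\int_a^by'h\,dr=-4(d-1)\int_a^br(y')^2\,dr<0.\qedhere
$$
\end{proof}

We combine it with the factorisation behind the order reduction principle of \cite{leylekian}. Here $B_r$ denotes the ball of radius $r$ centred at $0$.

\begin{corollary}\label{cor:nodouble}
If $u$ is a radial eigenfunction of the Dirichlet bilaplacian in $B_b$, then $u^2+|\nabla u|^2>0$ in $B_b\setminus\{0\}$.
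\end{corollary}

\begin{proof}
Let $\mu$ be the eigenvalue, and suppose that $u(a)=u'(a)=0$ for some $0<a<b$. The function $p:=\Delta u+\sqrt\mu\,u$ solves $\Delta p=\sqrt\mu\,p$, so $p^2$ is subharmonic. Hence $u''(a)^2=p(a)^2\leq p(b)^2=u''(b)^2$. Since $u$ is analytic, it does not vanish identically on $[a,b]$, and this contradicts Lemma \ref{lem:shell}.
\end{proof}

\section{Proofs of Theorem \ref{thm:stable} and Theorem \ref{thm:critical}}\label{sec:proofs}

We shall use that $C_c^\infty(B_b\setminus\{0\})$ is dense in $H_0^2(B_b)$ when $d\geq5$.

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Write $\Gamma=\Gamma(\Omega)$, and let $u$ be a first eigenfunction, which is radial by Proposition \ref{prop:radial}.

\emph{Step 1: reduction to a ball or a shell.} The set $I:=\{r>0:\partial B_r\cap\Omega\neq\emptyset\}$ is open. Since $u$ solves $\Delta^2u=\Gamma u$ in $\Omega$, its profile solves the radial equation on $I$, and is analytic there. Choose a component $(a,b)$ of $I$ on which it does not vanish identically. Let $A:=\{a<|x|<b\}$ if $a>0$, and $A:=\{|x|<b\}$ if $a=0$. We have $u\neq0$ a.e. in $A$ and $u=0$ a.e. outside $\Omega$. Hence $|A\setminus\Omega|=0$, and in particular $b<\infty$.

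As $\partial A\cap\Omega=\emptyset$, multiplication by $\mathbf 1_A$ maps $C_c^\infty(\Omega)$ into $C_c^\infty(\Omega\cap A)$. Thus $\mathbf 1_Au$ belongs to $H_0^2(\Omega)\cap H_0^2(A)$ and is again a first eigenfunction of $\Omega$. We replace $u$ by this function, normalised so that $M(u)=1$. It solves $\Delta^2u=\Gamma u$ in $A\setminus\{0\}$, hence in $A$ by the density recalled above.

\emph{Step 2: $\Omega$ has full measure in a ball.} By (\ref{eq:first}) and Lemma \ref{lem:hadamard}, with $\alpha$ as in (\ref{eq:alpha}),
\begin{equation}\label{eq:stationary}
\int_{\partial A}(\Delta u)^2\,V\cdot\vec n=\alpha^2\int_\Omega\dive V\qquad\text{for all }V\in C_c^\infty(\R^d,\R^d).
\end{equation}
Taking $V$ supported outside $\overline A$, we see that $\mathbf 1_\Omega$ is a.e. constant on each component of $\R^d\setminus\overline A$. On the unbounded component the constant is $0$.

Suppose that $a>0$, and let $\sigma\in\{0,1\}$ be the constant on $B_a$. With $\vec n$ the outward normal of $A$,
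$$
\int_\Omega\dive V=\int_{\partial B_b}V\cdot\vec n+(1-\sigma)\int_{\partial B_a}V\cdot\vec n.
$$
Then (\ref{eq:stationary}) gives $u''(b)^2=\alpha^2$ and $u''(a)^2=(1-\sigma)\alpha^2$, which contradicts Lemma \ref{lem:shell}. Therefore $A$ is the ball $B:=B_b$, and $|\Omega\triangle B|=0$. Since $\Omega$ is open, $\Omega\subseteq B$.

\emph{Step 3: $u$ is the first eigenfunction of $B$.} So far, $u$ could be a higher radial mode of $B$; the proof of Theorem \ref{thm:critical} shows that the first order condition does not exclude this. Let $Q:=E-\Gamma M$ and $\psi\in C_c^\infty(B\setminus\{0\})$. By Corollary \ref{cor:nodouble},
$$
V:=-\frac{\psi\,\nabla u}{u^2+|\nabla u|^2}\qquad\text{and}\qquad\eta:=\frac{\psi\,u}{u^2+|\nabla u|^2}
$$
are smooth and compactly supported in $B$. The flow of $V$ preserves $B$, so $|\Omega_t|=|B|$. The function $v_t:=((1+t\eta)u)\circ\Phi_{-t}$ belongs to $H_0^2(\Omega_t)$. As $\eta u-V\cdot\nabla u=\psi$, we have $v_t=u+t\psi+O(t^2)$ in $H_0^2(B)$.

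Now $u$ lies in the kernel of the form $Q$ on $H_0^2(B)$. Hence $Q(v_t)=Q(v_t-u)=t^2Q(\psi)+O(t^3)$, and
$$
\Gamma(\Omega_t)\leq\Gamma+t^2Q(\psi)+O(t^3).
$$
Stability forces $Q(\psi)\geq0$. By density, $\Gamma(B)\geq\Gamma$, so $u$ is a first eigenfunction of $B$. Up to sign, it is therefore positive in $B$ \cite[Theorem 3.7]{GGS}. Any $\psi\in C_c^\infty(B)$ is then the product of $u\in H_0^2(\Omega)$ with the test function $\psi/u$, and so belongs to $H_0^2(\Omega)$. We conclude that $H_0^2(\Omega)=H_0^2(B)$.
\end{proof}

For Theorem \ref{thm:critical}, the idea is to turn the second radial mode of a ball into a first eigenfunction by pinning the plate along its nodal sphere. Placing a support at a node is a classical device for beams. Constraints on an inner sphere were used for another purpose in \cite{DSZratio}. The precise statement is the next proposition, which is proved in the appendix.

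\begin{proposition}\label{prop:pinned}
Let $d\geq3$. There exist $0<\rho<k$ and a nonzero radial $u\in H_0^2(B_k)$ such that $\Delta^2u=u$ in $B_k$, $u(\rho)=0$ and $\Gamma(B_k)<1$, with the following property. Every $v\in H_0^2(B_k)$ with zero trace on $\partial B_\rho$ satisfies $E(v)\geq M(v)$, with equality only if $v\in\R u$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:critical}]
Let $\rho,k,u$ be as in Proposition \ref{prop:pinned}, and let $B:=B_k$. Take a dense sequence $(h_n)$ of distinct points of $(-\rho,\rho)$, and set
$$
Z_N:=\partial B_\rho\cap\big\{x_d\in\{h_1,\dots,h_N\}\big\},\qquad\Omega^N:=B\setminus Z_N.
$$
The set $Z_N$ is a compact submanifold of codimension $2$, so $\Omega^N$ is connected.

We first check that $u\in H_0^2(\Omega^N)$. Let $\delta$ be the distance to $Z_N$, and let $\zeta$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For small $\varepsilon$, the function $\zeta_\varepsilon:=\zeta(\log\delta/\log\varepsilon)$ equals $1$ where $\delta\leq\varepsilon^2$ and $0$ where $\delta\geq\varepsilon$. It satisfies $|D^l\zeta_\varepsilon|\leq c\,\delta^{-l}/|\log\varepsilon|$ for $l=1,2$. As $|u|\leq c\,\delta$,
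$$
\|\zeta_\varepsilon u\|_{H^2}^2\leq c\,\varepsilon^2+\frac{c}{|\log\varepsilon|^2}\int_{\varepsilon^2}^{\varepsilon}\frac{d\delta}{\delta}\longrightarrow0.
$$
Thus $u$ is the limit of $(1-\zeta_\varepsilon)u\in H_0^2(\Omega^N)$. It is an eigenfunction of $\Omega^N$ with eigenvalue $1$.

We claim that $1$ is the first eigenvalue of $\Omega^N$, and is simple, for some $N$. Otherwise there are $v_N\in H_0^2(\Omega^N)$ with $M(v_N)=1$, $E(v_N)\leq1$ and $\int uv_N=0$. A subsequence converges weakly in $H_0^2(B)$, and strongly in $L^2$, to some $v$ with the same three properties. The spaces $H_0^2(\Omega^N)$ are closed and decreasing, so $v$ belongs to all of them.

The trace of $v$ on $\partial B_\rho$ lies in $H^1(\partial B_\rho)$. Seen as a function of $x_d\in(-\rho,\rho)$ with values in $L^2(\mathbb S^{d-2})$, it is therefore continuous. It vanishes at each $h_n$ by continuity of traces, hence identically. Proposition \ref{prop:pinned} gives $v\in\R u$, which is absurd. We fix such an $N$ and set $\Omega:=\Omega^N$. Then $\Gamma(\Omega)=1>\Gamma(B)$.

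It remains to show that $\Omega$ is critical. By (\ref{eq:pullback}), $\Gamma(\Omega_t)$ is the least eigenvalue of a smooth family of quadratic forms on the fixed space $H_0^2(\Omega)$. Being simple at $t=0$, it is differentiable there, with the same derivative as $E(u_t)/M(u_t)$ (see \cite{kato}). By Lemma \ref{lem:hadamard} applied in $B$,
$$
\frac{d}{dt}\Big|_{t=0}\log G(\Omega_t)=e'-m'+\tfrac4dw'=\left(\frac{4}{d|B|}-\frac{u''(k)^2}{E(u)}\right)\int_{\partial B}V\cdot\vec n.
$$
If $V(x)=x$ near $\overline B$, the left-hand side vanishes by scale invariance. The constant in brackets is therefore zero, and the derivative vanishes for every $V$.
\end{proof}

\section{Consequences of Theorem \ref{thm:stable}}\label{sec:consequences}

The first consequence is that every other shape can be improved by an arbitrarily small smooth deformation.

\begin{corollary}\label{cor:descent}
Let $d\geq5$, and let $\Omega$ be an open set with $0<|\Omega|<\infty$ which is not a ball up to a set of zero capacity. Then there are $V\in C_c^\infty(\R^d,\R^d)$ and $c>0$ such that the sets $\widetilde\Omega_t:=(|\Omega|/|\Omega_t|)^{1/d}\,\Omega_t$ satisfy
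$$
|\widetilde\Omega_t|=|\Omega|,\qquad\Gamma(\widetilde\Omega_t)\leq\Gamma(\Omega)-ct^2\qquad\text{for all small }t>0.
$$
In particular, $\Omega$ is not a local minimiser of $\Gamma$ at fixed volume for the distance $|\Omega\triangle\Omega'|$, even among sets diffeomorphic to $\Omega$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:stable}, (\ref{eq:S}) fails for some $V$. It suffices to note that $\Gamma(\widetilde\Omega_t)=|\Omega|^{-4/d}G(\Omega_t)$ and that $|\widetilde\Omega_t\triangle\Omega|\to0$.
\end{proof}

For $d\geq5$, the conclusions of Theorems 1 and 2 of \cite{leylekian} thus hold for all $C^4$ local minimisers, with no assumption on the connectedness of $\partial\Omega$, on $\int_\Omega u$ or on $\partial_n\Delta u$.

The second consequence concerns plates confined to a container, the setting of \cite{stollenwerk}. The Rayleigh inequality does not identify the minimisers when the ball does not fit.

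\begin{corollary}
Let $d\geq5$, and let $D\subseteq\R^d$ be a bounded open set containing no ball of volume $c$. If $\Omega$ minimises $\Gamma$ among the open subsets of $D$ of volume $c$, then $\overline\Omega\cap\partial D\neq\emptyset$.
\end{corollary}

\begin{proof}
Suppose that $\overline\Omega\subseteq D$. For any $V$, the sets $\widetilde\Omega_t$ lie in $D$ for small $t$, so $\Omega$ is stable. By Theorem \ref{thm:stable}, $\overline\Omega$ is a closed ball of volume $c$, a contradiction.
\end{proof}

\appendix
\section*{Appendix}

\begin{proof}[Proof of Proposition \ref{prop:pinned}]
\emph{Step 1: the eigenfunction.} Let $j$ and $i$ be the radial solutions in $\R^d$ of $\Delta j=-j$ and $\Delta i=i$ with $j(0)=i(0)=1$. Then $|j|\leq1<i$ for $r>0$. Let $z_1<z_2<z_3$ be the first positive zeros of $j$. The function $W:=r^{d-1}(j'i-ji')$ satisfies $W(0)=0$ and $W'=-2r^{d-1}ij$, and $W(z_n)$ has the sign of $(-1)^n$. Its first two positive zeros are therefore some $\gamma\in(z_1,z_2)$ and $k\in(z_2,z_3)$.

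The quotient $f:=j/i$ has derivative $W/(r^{d-1}i^2)$, which is negative on $(0,\gamma)$ and positive on $(\gamma,k)$. Since $f(0)=1$, $f(z_1)=0$ and $0<f(k)<1$, there is a unique $\rho\in(0,z_1)$ with $f(\rho)=f(k)$. The function $u:=f(k)\,i-j$ solves $\Delta^2u=u$, and
$$
u(k)=u'(k)=0,\qquad u(\rho)=0<u'(\rho),\qquad u>0\ \text{ on }(\rho,k).
$$
Similarly, $f(\gamma)\,i-j$ is an eigenfunction in $B_\gamma$ with eigenvalue $1$, so $\Gamma(B_k)\leq(\gamma/k)^4<1$. From now on $Q:=E-M$.

\emph{Step 2: the two clamped pieces.} The first Dirichlet eigenvalue of the Laplacian in $B_\rho$ is $(z_1/\rho)^2$. Hence $\Gamma(B_\rho)\geq(z_1/\rho)^4>1$. Let $A:=\{\rho<|x|<k\}$, and let $\mu$ be the least eigenvalue of the Dirichlet bilaplacian on radial functions in $A$. We show that $\mu>1$.

The resolvent preserves positivity on radial functions. Indeed, let $\phi\in H_0^2(A)$ be radial with $0\leq\Delta^2\phi\in L^2(A)$. In the variable $\tau=r^{2-d}$, the radial Laplacian is a positive function times $\partial_\tau^2$. So $\Delta\phi$ is convex in $\tau$, and $\{\Delta\phi<0\}$ is an interval. Thus $\phi$ is successively convex, concave and convex in $\tau$, some pieces being possibly empty. The boundary conditions make $\phi$ nonnegative on the two outer pieces, and hence on the middle one.

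Consequently $\mu$ has a radial eigenfunction $\phi\geq0$. We have $\phi''(\rho)\geq0$, and the inequality is strict by Lemma \ref{lem:shell}. Green's formula gives
$$
(\mu-1)\int_Au\phi=|\partial B_\rho|\,u'(\rho)\,\phi''(\rho)>0,
$$
so that $\mu>1$.

\emph{Step 3: radial functions.} Let $v\in H_0^2(B_k)$ be radial with $v(\rho)=0$. Choose $t$ with $(v-tu)'(\rho)=0$. Then $v-tu$ is the sum of an element of $H_0^2(B_\rho)$ and a radial element of $H_0^2(A)$. Since $u$ is in the kernel of $Q$, Step 2 gives $Q(v)=Q(v-tu)\geq0$, with equality only if $v=tu$.

\emph{Step 4: general functions.} We separate the radial and angular parts of the energy; a related comparison is used in \cite{INN}. Write $v=\sum_nv_n(r)Y_n(\theta)$, where $(Y_n)$ is a basis of spherical harmonics, orthonormal for the normalised measure on $\Sph$. We regard each $v_n$ as a radial function on $\R^d$. If $v\in C_c^\infty(B_k)$, then $v_n$ is Lipschitz and $|D^2v_n|\leq c_n/|x|$, so $v_n\in H_0^2(B_k)$ because $d\geq3$. Moreover $M(v)=\sum_nM(v_n)$ and $\|Lv-\Delta_\theta v\|^2=\sum_nE(v_n)$. Lemma \ref{lem:cross} and the inequality $\|\Delta_\theta v\|^2\geq(d-1)\|\nabla_\theta v\|^2$ yield
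$$
E(v)-\sum_nE(v_n)=\|\Delta_\theta v\|^2+2\|\partial_s\nabla_\theta v\|^2+2(d-4)\|\nabla_\theta v\|^2\geq2\|\partial_s\nabla_\theta v\|^2.
$$
By density, these facts extend to all $v\in H_0^2(B_k)$. If $v$ has zero trace on $\partial B_\rho$, then $v_n(\rho)=0$ for all $n$, and Step 3 gives
$$
Q(v)\geq\sum_nQ(v_n)+2\|\partial_s\nabla_\theta v\|^2\geq0.
$$
In case of equality, $\nabla_\theta v$ is independent of $s$. It vanishes outside $B_k$, hence everywhere. So $v$ is radial, and $v\in\R u$ by Step 3.
\end{proof}

\end{document}
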